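\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{tikz}
\usetikzlibrary{positioning,arrows.meta}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\eqv}{=_{\mathsf v}}
\newcommand{\thunk}[1]{\lceil #1\rceil}
\newcommand{\num}[1]{\overline{#1}}
\newcommand{\cons}[1]{\langle #1\rangle}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\true}{\mathtt{tt}}
\newcommand{\false}{\mathtt{ff}}
\newcommand{\cI}{\mathtt I}
\newcommand{\cK}{\mathtt K}
\newcommand{\cS}{\mathtt S}
\newcommand{\cY}{\mathtt Y}
\newcommand{\cE}{\mathtt E}
\newcommand{\cU}{\mathtt U}
\newcommand{\cW}{\mathtt W}
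\newcommand{\ceq}{\mathtt{eq}}
\newcommand{\csucc}{\mathtt{succ}}
\newcommand{\park}{\mathtt{park}}
\newcommand{\test}{\mathtt{test}}
\newcommand{\ite}[3]{\mathsf{if}\ #1\ \mathsf{then}\ #2\ \mathsf{else}\ #3}
\newcommand{\app}{\mathsf{app}}
\newcommand{\abs}{\mathsf{abs}}
\newcommand{\fix}{\mathsf{fix}}
\newcommand{\im}{\mathsf{im}}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\newcommand{\nat}{\mathbb N}
\newcommand{\systemV}{\mathcal V}

\title{No Domain Model of the $\lambda$-Calculus\\ Has a Recursively Enumerable Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{semantic interpretation} of the $\lambda$-calculus, whether given by a domain or by an intersection type system, identifies convertible terms. Honsell and Ronchi Della Rocca asked whether a Scott-continuous model can identify nothing else. Berline, Manzonetto and Salibra conjectured that the equational theory of such a model is never even recursively enumerable.

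We prove this conjecture, and hence answer the question negatively, for every reflexive \emph{continuous domain} and for every reflexive cpo in which the two Booleans have a meet. No effectivity or extensionality is assumed. The same argument applies to models based on stable maps, hypercoherences and relations, and to \emph{call-by-value} models.

We construct closed terms that denote, in all these models at once, the least definable element and the least fixed-point operator on definable elements. From this we deduce that the theory of each non-trivial model is $\Pi^0_2$-hard, as is every consistent theory containing the equations common to all of them. The bound is optimal, and it also excludes the least sensible theory $\mathcal H$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many questions about a calculus become easier once its terms are interpreted in a structure where conversion turns into equality. A recent example is the work of Barenbaum, Kesner and Milicich~\cite{BKM}. They use two non-idempotent intersection type systems, $\systemV$ and $\mathcal U$, to show that useful call-by-value evaluation terminates on the same terms as the Value Substitution Calculus of Accattoli and Paolini~\cite{AP12}.

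Arguments of this kind rest on subject reduction and subject expansion, which say that convertible terms have the same types. The converse is a basic question about the method. How many \emph{other} terms does an interpretation identify? Could finer types capture conversion exactly, or at least some equality that can be axiomatised?

\paragraph{Intersection Types and Models.}
Intersection type systems are syntactic presentations of denotational models. Idempotent systems describe Scott's continuous semantics through filter models~\cite{BCD83,CDHL84}, while non-idempotent ones describe the relational semantics~\cite{BEM07,Ehr12}. In both cases the \defn{theory} of the model is the set of equations between terms with the same denotation.

These frameworks leave a great deal of freedom. Types may be recursive, there may be uncountably many of them, and their structure need not be computable. For instance, Curry's fixed-point combinator need not compute least fixed points~\cite{Park76}, and the looping term $\Omega$ can be made equal to any chosen closed term~\cite{BB79}. An obstruction to exactness must therefore work without any control over the types.

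\paragraph{Motivation and Goal of this Paper.}
Honsell and Ronchi Della Rocca~\cite{HR92} asked whether some model of the continuous semantics has exactly the theory $\lambda\beta$, or $\lambda\beta\eta$. This is Problem~22 of the TLCA list~\cite{TLCA}; see also~\cite{Ber00,HP09}. Di Gianantonio, Honsell and Plotkin~\cite{DHP95} obtained a model of exactly $\lambda\beta\eta$ after weakening continuity to $\omega_1$-continuity. Selinger~\cite{Sel03} showed that, in an ordered model of exactly $\lambda\beta$ or $\lambda\beta\eta$, distinct denotations of closed terms are incomparable.

Negative answers are known for particular classes. Bucciarelli and Salibra~\cite{BS08} excluded $\lambda\beta$ for graph models, and Carraro and Salibra~\cite{CS09} excluded $\lambda\beta\eta$ for extensional Scott domains. Berline, Manzonetto and Salibra~\cite{BMS09} excluded both theories for \emph{effective} models, and all recursively enumerable (r.e.) theories for effective stable and strongly stable models. They conjectured that no model of the continuous semantics or its refinements has an r.e.\ theory.

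Our goal is to prove this conjecture for all domains, by an argument that applies equally to call-by-name and to call-by-value.

\paragraph{Contributions and Structure of the Paper.}
The main idea is to consider a loop that compares $n$ with itself for $n=0,1,2,\dots$, and exits if the comparison fails. The loop never exits. However, a finite amount of information cannot distinguish all numerals. Hence every finite approximation of the loop also approximates a loop that \emph{does} exit, and the exit can be programmed at will.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:finitary} calls an interpretation \emph{finitary} when the comparison can be approximated in this way. The remaining results fall into two groups.

\paragraph{The syntactic results.}
In Section~\ref{sec:least} we construct a closed term $\cU$ lying below every closed term in every finitary interpretation (Theorem~\ref{thm:least-term}). We then use $\cU$ to define least solutions of recursive equations (Theorem~\ref{thm:least-solution}). In Section~\ref{sec:hard} we deduce (Theorem~\ref{thm:hard}):
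\begin{center}
\textbf{(Prop$_{\mathbf 1}$)}: A consistent theory containing the equations\\ valid in all finitary interpretations is $\Pi^0_2$-hard.
\end{center}

\paragraph{The semantic results.}
Section~\ref{sec:approx} treats models in which the identity has finite approximations. These include the stable and relational models, and system $\systemV$. Section~\ref{sec:cpo} treats reflexive cpos that may have no such approximations. Together they give:
\begin{center}
\textbf{(Prop$_{\mathbf 2}$)}: Reflexive domains, and reflexive cpos\\ in which the Booleans have a meet, are finitary.
\end{center}

Section~\ref{sec:main} combines the two properties, as shown in Figure~\ref{fig:results}. The theory of a non-trivial model in any of these classes is not $\Sigma^0_2$. In particular it is not r.e., and it is none of $\lambda\beta$, $\lambda\beta\eta$, $\mathcal H$ and $\mathcal H\eta$ (Corollary~\ref{cor:main}). We also give one explicit equation that holds in all these models but not in $\lambda\beta\eta$ (Corollary~\ref{cor:explicit}).

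The original question and the conjecture can also be read as being about arbitrary cpos. We do not settle them for cpos that are not continuous and in which, moreover, the Booleans have no meet.

\begin{figure}[t]
\centering
\begin{tikzpicture}[node distance=0.5cm and 2.3cm, ar/.style={-{Latex}}]
\node (a) {Approximable identity};
\node[below=of a] (b) {Booleans have a meet};
\node[below=of b] (c) {Continuous domain};
\node[right=of b] (f) {Finitary};
\node[right=of f] (h) {$\Pi^0_2$-hard theory};
\draw[ar] (a.east) -- node[above right] {\tiny Section~\ref{sec:approx}} (f);
\draw[ar] (b) -- node[above,pos=0.4] {\tiny Theorem~\ref{thm:meet}} (f);
\draw[ar] (c.east) -- node[below right] {\tiny Theorem~\ref{thm:domain}} (f);
\draw[ar] (f) -- node[above] {\tiny Theorem~\ref{thm:hard}} (h);
\end{tikzpicture}
\caption{From non-trivial models to the complexity of their theories}
\label{fig:results}
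\end{figure}

\section{Preliminaries}
\label{sec:prelim}

This section collects the notions we need from domain theory (Subsection~\ref{sub:domains}) and from the $\lambda$-calculus (Subsection~\ref{sub:calculus}). It then defines interpretations and theories (Subsection~\ref{sub:interp}).

\subsection{Preliminary Notions on Domain Theory}
\label{sub:domains}

We follow~\cite{AJ94}. A \defn{dcpo} is a poset with suprema of directed sets, and a \defn{cpo} is a dcpo with a least element. We write $[D\to D']$ for the continuous maps, ordered pointwise, and $\dn a$ and $\up a$ for the sets of elements below and above $a$. A set is \defn{closed} if it is a lower set closed under directed suprema, and \defn{open} if its complement is closed.

We write $x\ll y$ if every directed set with supremum above $y$ has a member above $x$. An element $x$ is \defn{compact} if $x\ll x$. A \defn{domain} is a continuous cpo, that is, a cpo in which each $y$ is the directed supremum of the elements $x\ll y$. No countability is assumed. Moreover:
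\begin{itemize}
\item A map $\delta:D\to D$ is \defn{finitely separated} if there is a finite set $M\subseteq D$ such that, for every $x$, some $m\in M$ satisfies $\delta(x)\le m\le x$.
\item An \defn{FS-domain} is a domain whose identity is a directed supremum of finitely separated continuous maps. Scott domains and bifinite domains are examples.
\item An \defn{L-domain} is a domain in which every $\dn a$ is a complete lattice.
\end{itemize}

\begin{thm}[{Jung~\cite{Jung90}; see~\cite[Section~4.3]{AJ94}}]
\label{thm:jung}
Every cartesian closed full subcategory of the category of domains and continuous maps consists of FS-domains or consists of L-domains.
\end{thm}

In an L-domain, we write $\bigvee_a X$ for the supremum of $X\subseteq\dn a$ in the lattice $\dn a$. If $a\le a'$, then $\bigvee_{a'}X\le a$, and therefore
\begin{equation}
\label{eq:relative}
\textstyle\bigvee_a X=\bigvee_{a'}X .
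\end{equation}
The following standard fact is proved in Appendix~\ref{app}.

\begin{lem}[Step Functions]
\label{lem:step}
Let $D$ be an L-domain, and let $\varphi:D\to D$ be a continuous map with values in some $\dn a$. Then $\varphi$ is the directed supremum of continuous maps $\psi$ that have finite image and satisfy $\psi(x)\ll\varphi(x)$ for all $x$.
\end{lem}

\subsection{The Call-by-Value Conversion}
\label{sub:calculus}

All our programs are written in Plotkin's call-by-value calculus~\cite{Plo75}. Its conversion is contained in $\beta$-conversion, so that one construction serves both calling disciplines. Given a set of constants $c$, the syntax is:
\[
\begin{array}{rlll}
\defn{(Terms)} & t,u & ::= & x\mid c\mid \lambda x.t\mid t\,u\\
\defn{(Values)} & v & ::= & x\mid c\mid\lambda x.t
\end{array}
\]
A term is \defn{pure} if it has no constants. We write $\eqv$ for the congruence generated by $(\lambda x.t)\,v=t\{x:=v\}$. It applies in all contexts, including under abstractions.

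We use the usual combinators $\cI,\cK,\cS$ and the Booleans $\true:=\cK=\lambda x.\lambda y.x$ and $\false:=\lambda x.\lambda y.y$. The \defn{thunk} of $t$ is $\thunk t:=\lambda z.t$ with $z$ fresh, so that $\thunk t\,v\eqv t$. We also let
\[
\ite t u s\;:=\;t\,\thunk u\,\thunk s\,\cI
\qquad\qquad
\cY:=\lambda h.(\lambda a.h\,\thunk{a\,a})(\lambda a.h\,\thunk{a\,a}).
\]
The conditional behaves as expected on $\true$ and $\false$, and $\cY\,v\eqv v\,\thunk{\cY\,v}$.

Functions may be defined by recursion. Given a term $t$ with free variables among $g,x_1,\dots,x_k$, where $k\ge1$, put $A:=\lambda a.\lambda x_1\ldots x_k.\,t\{g:=\lambda x.a\,a\,x\}$ and $G:=\lambda x.A\,A\,x$. Then $G$ is a closed value and
\[
G\,v_1\cdots v_k\eqv t\{g:=G,\ x_1:=v_1,\dots,x_k:=v_k\}.
\]

The \defn{numerals} are the values $\num0:=\lambda x.\lambda y.x$ and $\num{n+1}:=\lambda x.\lambda y.y\,\num n$. As usual, every total recursive function or predicate is represented on numerals, up to $\eqv$, by a closed pure value. We write $\csucc$ and $\ceq$ for values representing successor and equality. We also need an enumerator, whose construction is recalled in Appendix~\ref{app}.

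\begin{lem}[Enumeration]
\label{lem:enum}
There is a closed pure value $\cE$ such that, for every closed pure term $t$, we have $\cE\,\num n\eqv t$ for infinitely many $n$.
\end{lem}

\subsection{Interpretations and Theories}
\label{sub:interp}

An \defn{interpretation} consists of a set of constants and a preorder $\sqsubseteq$ on the closed terms over them, such that:
\begin{itemize}
\item[(I1)] $t\eqv u$ implies $t\sqsubseteq u$;
\item[(I2)] $t\sqsubseteq u$ implies $C[t]\sqsubseteq C[u]$, for every context $C$ without free variables.
\end{itemize}
We write $t\simeq u$ when $t\sqsubseteq u\sqsubseteq t$.

A \defn{theory} is an equivalence relation on closed pure terms that contains $\eqv$ and is preserved by pure contexts without free variables. It is \defn{consistent} if it does not equate $\true$ and $\false$. The theory of an interpretation is the restriction of $\simeq$ to pure terms. The interpretation is \defn{non-trivial} if this theory is consistent.

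An ordinary $\lambda$-theory is determined by its closed equations, so it is a theory in this sense. Recall that $\mathcal H$ is generated by equating all unsolvable terms, and that $\mathcal H\eta$ is its extension with $\eta$. Both are consistent and $\Sigma^0_2$~\cite[Chapter~16]{Bar84}. Hardness always refers to many-one reductions.

\begin{exa}
\label{exa:cpo}
A \defn{reflexive cpo} is a cpo $D$ with continuous maps $\app:D\to[D\to D]$ and $\abs:[D\to D]\to D$ such that $\app\circ\abs$ is the identity. We write $x\cdot y$ for $\app(x)(y)$. Take the elements of $D$ as constants. The usual semantics $\sem{\_}$ validates $\beta$-conversion and is continuous in every variable and constant. Letting $t\sqsubseteq u$ mean $\sem t\le\sem u$ thus gives an interpretation. When working in $D$, we identify a closed term with its denotation.
\end{exa}

\section{Finitary Interpretations}
\label{sec:finitary}

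In this section we isolate the only property of a model that our results use, and we give a first criterion for it. The property concerns the following test:
\begin{align*}
\park&:=\lambda b.\,\cY\,\bigl(\lambda r.\ \ite b\cK{(\ite b\cS{(\ite b{r\,\cI\,(r\,\cI)}\false)})}\bigr),\\
\test&:=\lambda x.\,\park\,(\ceq\,x\,x).
\end{align*}
Unfolding $\cY$ once gives $\park\,\true\eqv\true$ and $\park\,\false\eqv\false$. Hence $\test\,\num n\eqv\true$ for every $n$. The particular shape of $\park$ plays no role until Section~\ref{sec:cpo}.

\begin{defi}[Finitary Interpretation]
An interpretation is \defn{finitary} if there is a set $\Delta$ of closed values such that:
\begin{itemize}
\item[(F1)] for each $d\in\Delta$, we have $d\,\num n\sqsubseteq\true$ for all $n$, and $d\,\num n\sqsubseteq\false$ for all but finitely many $n$;
\item[(F2)] for all closed $t$ and $u$, if $t\,d\sqsubseteq u$ for every $d\in\Delta$, then $t\,\test\sqsubseteq u$.
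\end{itemize}
We write $\Fin$ for the intersection of the theories of all finitary interpretations.
\end{defi}

Thus $\test$ always succeeds, but it is a limit of tests that are undecided on all large numerals. This happens in particular when the identity is a limit of maps that cannot tell all numerals apart.

\begin{lem}[Colouring]
\label{lem:colour}
An interpretation is finitary if there is a set $\Theta$ of closed values such that:
\begin{itemize}
\item[(C1)] for each $c\in\Theta$ there is a partition of $\nat$ into finitely many blocks such that $c\,\num n\sqsubseteq\num m$ whenever $n$ and $m$ are in the same block, including when $n=m$;
\item[(C2)] for all closed $t$ and $u$, if $t\,c\sqsubseteq u$ for every $c\in\Theta$, then $t\,\cI\sqsubseteq u$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\Delta$ consist of the values $d_c:=\lambda x.\,\park\,(\ceq\,x\,(c\,x))$ for $c\in\Theta$. If $n$ and $m$ are in the same block for $c$, then $d_c\,\num n\sqsubseteq\park\,(\ceq\,\num n\,\num m)$. Taking $m=n$ gives $d_c\,\num n\sqsubseteq\true$. All but finitely many $n$ share their block with some $m\ne n$, and for those $d_c\,\num n\sqsubseteq\false$. This proves (F1).

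For (F2), suppose that $t\,d_c\sqsubseteq u$ for all $c$. Let $t':=\lambda y.\,t\,(\lambda x.\,\park\,(\ceq\,x\,(y\,x)))$. Then $t'\,c\eqv t\,d_c$ and $t'\,\cI\eqv t\,\test$, so we conclude by (C2).
\end{proof}

\section{Least Terms and Least Solutions}
\label{sec:least}

Throughout this section, $\sqsubseteq$ is an arbitrary finitary interpretation. The terms we construct do not depend on it. We first study a loop guarded by $\test$, and then use that loop twice: to define a least term, and to solve recursive equations.

Define a closed pure value $\cW$ by recursion, so that for all values $d,f,g$ and all $n$:
\begin{equation}
\label{eq:loop}
\cW\,d\,f\,g\,\num n\ \eqv\ \ite{d\,\num n}{f\,\num n\,\thunk{\cW\,d\,f\,g\,\num{n+1}}}{g\,\num n}.
\end{equation}
Here $d$ is the guard, $f$ is the body and $g$ is the exit. When the guard is $\test$, the exit is never taken. It nevertheless bounds the meaning of the loop.

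\begin{lem}[Exit]
\label{lem:exit}
Let $f$ and $g$ be closed values, let $k\in\nat$, and let $(u_n)_{n\ge k}$ be closed terms such that:
\begin{enumerate}
\item $f\,\num n\,\thunk{u_{n+1}}\sqsubseteq u_n$ for all $n\ge k$;
\item $g\,\num n\sqsubseteq u_n$ for infinitely many $n$.
\end{enumerate}
Then $\cW\,\test\,f\,g\,\num k\sqsubseteq u_k$.
\end{lem}
\begin{proof}
Fix $d\in\Delta$, and write $w_n:=\cW\,d\,f\,g\,\num n$. By (F1) and (2), there is $N\ge k$ with $d\,\num N\sqsubseteq\false$ and $g\,\num N\sqsubseteq u_N$. We show that $w_n\sqsubseteq u_n$ by downward induction on $n$, from $N$ to $k$.
\begin{itemize}
\item Case $n=N$. By \eqref{eq:loop} and (I2), replacing the guard by $\false$ gives $w_N\sqsubseteq g\,\num N\sqsubseteq u_N$.
\item Case $n<N$. Since $d\,\num n\sqsubseteq\true$, we obtain
\[
w_n\sqsubseteq f\,\num n\,\thunk{w_{n+1}}\sqsubseteq f\,\num n\,\thunk{u_{n+1}}\sqsubseteq u_n,
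\]
using the induction hypothesis and (1).
\end{itemize}
Thus $(\lambda x.\,\cW\,x\,f\,g\,\num k)\,d\sqsubseteq u_k$ for every $d\in\Delta$, and (F2) gives the result.
\end{proof}

Our first application is a loop whose body does nothing and whose exits run through all closed pure terms:
\[
\cU:=\cW\,\test\,(\lambda x.\lambda r.\,r\,\cI)\,\cE\,\num0 .
\]

\begin{thm}[Least Closed Term]
\label{thm:least-term}
For every closed pure term $t$, we have $\cU\sqsubseteq t$. Moreover, $\cU\,v\simeq\cU$ for every closed pure value $v$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:exit} with $u_n:=t$ for all $n$. Condition (1) holds by conversion, and condition (2) holds by Lemma~\ref{lem:enum}. Hence $\cU\sqsubseteq t$.

In particular $\cU\sqsubseteq\cU\,v$ and $\cU\sqsubseteq\thunk\cU$. The latter gives $\cU\,v\sqsubseteq\thunk\cU\,v\eqv\cU$.
\end{proof}

We now use $\cU$ itself as the exit. For a closed pure value $f$, let
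\[
L^f_n:=\cW\,\test\,f\,\thunk\cU\,\num n .
\]

\begin{thm}[Least Solutions]
\label{thm:least-solution}
Let $f$ be a closed pure value.
\begin{enumerate}
\item For all $n$, we have $L^f_n\eqv f\,\num n\,\thunk{L^f_{n+1}}$.
\item Let $(u_n)_{n\ge k}$ be closed pure terms such that $f\,\num n\,\thunk{u_{n+1}}\sqsubseteq u_n$ for all $n\ge k$. Then $L^f_k\sqsubseteq u_k$.
\end{enumerate}
\end{thm}
\begin{proof}
Item (1) follows from \eqref{eq:loop} and $\test\,\num n\eqv\true$. Item (2) follows from Lemma~\ref{lem:exit}, since $\thunk\cU\,\num n\eqv\cU\sqsubseteq u_n$ for all $n\geq k$ by Theorem~\ref{thm:least-term}.
\end{proof}

The following consequence is not needed later, but it is worth comparing with Park's example~\cite{Park76}. Although Curry's combinator can fail to give least fixed points, there is a term that always does so among definable elements.

\begin{cor}[Least Fixed Points]
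There is a closed pure term $\cY^*$ such that, for every closed pure value $h$ and every closed pure term $t$:
\[
h\,(\cY^*h)\simeq\cY^*h,\qquad\text{and}\qquad h\,t\sqsubseteq t\ \text{ implies }\ \cY^*h\sqsubseteq t .
\]
\end{cor}
\begin{proof}
Let $\cY^*:=\lambda y.\,\cW\,\test\,(\lambda x.\lambda r.\,y\,(r\,\cI))\,\thunk\cU\,\num0$, and let $f:=\lambda x.\lambda r.\,h\,(r\,\cI)$. Then $\cY^*h\eqv L^f_0$ and $L^f_n\eqv h\,L^f_{n+1}$. We apply Theorem~\ref{thm:least-solution}(2) three times. With $u_n:=L^f_{n+1}$ it gives $L^f_0\sqsubseteq L^f_1$. With $k=1$ and $u_n:=L^f_{n-1}$ it gives $L^f_1\sqsubseteq L^f_0$. Hence $h\,L^f_0\simeq h\,L^f_1\simeq L^f_0$. With $u_n:=t$ it gives the second claim.
\end{proof}

\section{Hardness of the Induced Theories}
\label{sec:hard}

In this section we prove \textbf{(Prop$_{\mathbf 1}$)}. We compare an infinite stream with a stream that may stop producing output. This is the familiar way of showing that equality of B\"ohm trees is $\Pi^0_2$-hard. An arbitrary model need not respect B\"ohm trees, but Theorem~\ref{thm:least-solution} provides particular streams on which it must.

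Write $\cons t:=\lambda x.\,x\,\thunk t$. For closed $t$ and $u$ we have
\begin{equation}
\label{eq:cons}
\cons t\,(\lambda r.\,r\,\cI)\eqv t
\qquad\text{and}\qquad
\cons t\,\thunk u\eqv u .
\end{equation}

\begin{exa}
\label{exa:stream}
Let $R_n:=L^f_n$ for $f:=\lambda y.\lambda r.\lambda x.\,x\,r$. Then $R_n\eqv\cons{R_{n+1}}$, so that $R_0$ unfolds to the infinite stream $\cons{\cons{\cdots}}$.
\end{exa}

\begin{thm}[Hardness]
\label{thm:hard}
Let $\mathcal T$ be a consistent theory containing $\Fin$. Then $\mathcal T$ is $\Pi^0_2$-hard. More precisely, the $\mathcal T$-equivalence class of $R_0$ is $\Pi^0_2$-hard.
\end{thm}
\begin{proof}
Let $A\subseteq\nat$ be a $\Pi^0_2$ set. There is a recursive predicate $\chi$ such that $e\in A$ if and only if $\chi(e,n)$ holds for infinitely many $n$. Let the closed pure value $\mathtt{chi}$ represent $\chi$. Given $e$, define
\[
f_e:=\lambda y.\lambda r.\ \ite{\mathtt{chi}\,\num e\,y}{\lambda x.\,x\,r}{r\,\cI}
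\qquad\text{and}\qquad
P_n:=L^{f_e}_n .
\]
For closed $t$, the term $f_e\,\num n\,\thunk t$ converts to $\cons t$ if $\chi(e,n)$ holds, and to $t$ otherwise. Accordingly, $P_n$ converts to $\cons{P_{n+1}}$ or to $P_{n+1}$. The term $P_0$ is computable from $e$. We show that $e\in A$ if and only if $\mathcal T$ equates $P_0$ and $R_0$.
\begin{itemize}
\item Case $e\in A$. We work in an arbitrary finitary interpretation.

Let $\gamma(n)$ be the number of $i<n$ such that $\chi(e,i)$ holds. The terms $u_n:=R_{\gamma(n)}$ satisfy $f_e\,\num n\,\thunk{u_{n+1}}\eqv u_n$. Hence $P_0\sqsubseteq R_0$ by Theorem~\ref{thm:least-solution}.

Conversely, let $n_0<n_1<\cdots$ enumerate the numbers $n$ such that $\chi(e,n)$ holds. The terms $u_i:=P_{n_i}$ satisfy $u_i\eqv\cons{P_{n_i+1}}\eqv\cons{u_{i+1}}$. The same theorem gives $R_0\sqsubseteq P_{n_0}\eqv P_0$.

Therefore the equation $P_0=R_0$ belongs to $\Fin$, and hence to $\mathcal T$.

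\item Case $e\notin A$. Suppose that $\chi(e,n)$ holds for exactly $k$ values of $n$, all smaller than $N$. In any finitary interpretation, Theorem~\ref{thm:least-solution} with $u_n:=\cU$ for $n\ge N$ gives $P_N\sqsubseteq\cU$. By Theorem~\ref{thm:least-term}, the equation $P_N=\cU$ thus belongs to $\Fin$.

Suppose that $\mathcal T$ equates $P_0$ and $R_0$. Applying both sides $k$ times to $\lambda r.\,r\,\cI$ and using \eqref{eq:cons}, we obtain $P_N=R_k$ in $\mathcal T$. Hence $\cU=\cons{R_{k+1}}$ in $\mathcal T$. By \eqref{eq:cons} and Theorem~\ref{thm:least-term}, the theory $\mathcal T$ then proves
\[
\true=\cU\,\thunk\true=\cU=\cU\,\thunk\false=\false,
\]
which contradicts its consistency.\qedhere
\end{itemize}
\end{proof}

\section{Models with an Approximable Identity}
\label{sec:approx}

We now turn to the models. In this section we apply Lemma~\ref{lem:colour}, first to call-by-name (Subsection~\ref{sub:cbn}) and then to call-by-value (Subsection~\ref{sub:cbv}).

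\subsection{Call-by-Name Models}
\label{sub:cbn}

Let $\mathbf C$ be a cartesian closed category whose hom-sets are dcpos, with continuous composition, pairing and currying. An object $D$ is \defn{reflexive} if the exponential $D\Rightarrow D$ is a retract of $D$. Closed terms then denote \defn{points}, that is, morphisms $1\to D$. Taking all points as constants and comparing denotations gives an interpretation, as in Example~\ref{exa:cpo}. We call a morphism $D\to D$ finitely separated if its action on points is finitely separated.

\begin{prop}[Approximable Reflexive Objects are Finitary]
\label{prop:cat}
Let $D$ be a reflexive object of $\mathbf C$ whose identity is a directed supremum of finitely separated morphisms. Then the interpretation given by $D$ is finitary.
\end{prop}
\begin{proof}
For $\delta:D\to D$, let $c_\delta$ be the point obtained by currying $\delta$ and composing with the embedding of $D\Rightarrow D$ into $D$. Then $\sem{c_\delta\,\num n}=\delta\circ\sem{\num n}$ and $c_{\mathrm{id}}=\sem\cI$. Let $\Theta$ consist of the points $c_\delta$ for $\delta$ in the given directed family.

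Fix $\delta$ in this family, with separating set $M$. Assign to each $n$ some $m_n\in M$ with $\delta\circ\sem{\num n}\le m_n\le\sem{\num n}$. The fibres of this assignment form a partition as required by (C1). Condition (C2) holds because $\sem{t\,c_\delta}$ is continuous in $\delta$.
\end{proof}

\begin{cor}
\label{cor:cbn}
The following models are finitary:
\begin{enumerate}
\item reflexive FS-domains;
\item reflexive objects of the category of dI-domains and stable maps~\cite{Berry78};
\item reflexive objects of the cartesian closed categories of coherence spaces~\cite{Gir87}, of hypercoherences~\cite{Ehr93}, and of the relational semantics~\cite{BEM07}.
\end{enumerate}
\end{cor}
\begin{proof}
Item (1) is immediate. In the other cases, hom-sets carry the stable order or the inclusion order. We exhibit the identity as a directed supremum of morphisms that take finitely many values on points. Such a morphism is separated by its own image, because it lies below the identity.

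For (2), take the stable projections $x\mapsto\bigvee\{p\in E\mid p\le x\}$, where $E$ ranges over the finite downward closed subsets of the poset of prime elements. For (3), restrict the identity to a finite subset $E$ of the web. The resulting morphism sends a point $x$ to $x\cap E$.
\end{proof}

\subsection{Call-by-Value Models}
\label{sub:cbv}

A \defn{call-by-value model} is a dcpo $V$ with a continuous retraction of $V$ onto $[V\to V_\bot]$, where $V_\bot$ is $V$ with a new least element (see~\cite{EHR92}). Values denote elements of $V$, terms denote elements of $V_\bot$, and application is strict in both arguments. This semantics validates $\eqv$. It therefore gives an interpretation whose constants are the elements of $V$.

\begin{prop}[Call-by-Value Models are Finitary]
\label{prop:cbv}
If $V_\bot$ is an FS-domain, then the interpretation given by $V$ is finitary.
\end{prop}
\begin{proof}
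For continuous $\delta:V_\bot\to V_\bot$, let $c_\delta\in V$ represent the restriction of $\delta$ to $V$. Again $\sem{c_\delta\,\num n}=\delta(\sem{\num n})$ and $c_{\mathrm{id}}=\sem\cI$, so the proof of Proposition~\ref{prop:cat} applies.
\end{proof}

The criterion can also be checked directly on a type system. We do so for system $\systemV$~\cite{BKRV23,BKM}, restricted to terms without explicit substitutions. Its types are $\sigma::=\alpha\mid\mathcal M\mid\mathcal M\to\sigma$, where a multi-type $\mathcal M$ is a finite multiset of types. Its rules are:
\[
\frac{}{x:\mathcal M\vdash x:\mathcal M}
\qquad
\frac{(\Gamma_i;x:\mathcal M_i\vdash t:\sigma_i)_{i\in I}}{+_{i\in I}\Gamma_i\vdash\lambda x.t:[\mathcal M_i\to\sigma_i]_{i\in I}}
\qquad
\frac{\Gamma\vdash t:[\mathcal M\to\sigma]\quad\Gamma'\vdash u:\mathcal M}{\Gamma+\Gamma'\vdash t\,u:\sigma}
\]

\begin{prop}[System $\systemV$ is Finitary]
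\label{prop:V}
There is a finitary interpretation whose theory equates two closed pure terms exactly when they have the same types in system $\systemV$.
\end{prop}
\begin{proof}
Introduce a constant $c_\Phi$ for each finite set $\Phi$ of multi-types, and type constants as if they were free variables. Call an environment \emph{admissible} if it gives each $c_\Phi$ only arrows $\mathcal M\to\mathcal M$ with $\mathcal M\in\Phi$. Let $\sem t$ be the set of types of $t$ in admissible environments, and let $t\sqsubseteq u$ mean $\sem t\subseteq\sem u$.

The substitution and anti-substitution lemmas~\cite[Lemmas 4.18 and 4.21]{BKRV23} imply that $(\lambda x.t)\,v$ and $t\{x:=v\}$ have the same typing judgements. As the rules are syntax-directed, this gives (I1). For (I2), we replace each subderivation for $t$ by one for $u$, noting that summands and sums of admissible environments are admissible.

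We have $\sem{c_\Phi\,\num n}=\Phi\cap\sem{\num n}$. Partitioning $\nat$ according to this finite set gives (C1). Finally, a derivation for $t\,\cI$ gives $\cI$ a multi-type $[\mathcal M_i\to\mathcal M_i]_{i\in I}$. It therefore yields a derivation of the same type for $t\,c_\Phi$, where $\Phi=\{\mathcal M_i\mid i\in I\}$. This gives (C2).
\end{proof}

\section{Reflexive Cpos and Domains}
\label{sec:cpo}

The identity of a reflexive cpo need not be approximable by finitely separated maps. In this section we approximate $\test$ by other means. We first find a sufficient condition on the common lower bounds of the Booleans (Subsection~\ref{sub:park}), and then verify it in L-domains (Subsection~\ref{sub:L}).

Throughout the section, $D$ is a reflexive cpo and $Z:=\dn\true\cap\dn\false$.

\subsection{Park Elements}
\label{sub:park}

We call $p\in D$ a \defn{Park element} if $p\le\cK$, $p\le\cS$ and $p\le p\cdot p$. The name refers to Park's model~\cite{Park76}, which has such an element other than $\bot$.

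\begin{lem}[Closure]
\label{lem:closure}
If $p$ is a Park element, then $\up p$ is closed under application and contains all closed pure terms. Moreover, $p\cdot x\le x$ and $p\cdot x\le p$ for every $x$.
\end{lem}
\begin{proof}
If $x,y\ge p$, then $x\cdot y\ge p\cdot p\ge p$. Every closed pure term is $\beta$-equal to a combination of $\cK$ and $\cS$, so it lies in $\up p$. The last two inequalities follow from $p\le\cI$ and $p\le\cK\cdot p$.
\end{proof}

The term $\park$ was designed to turn any element of $Z$ into a Park element. To see this, define for continuous $\psi:D\to D$
\[
\fix(\psi):=\cY\cdot\abs\bigl(r\mapsto\psi(r\cdot\cI)\bigr).
\]
The map $\fix$ is continuous, and $\fix(\psi)=\psi(\fix(\psi))$. By definition, $\park\cdot b=\fix(\varphi_b)$, where
\[
\varphi_b(x):=\ite b\cK{(\ite b\cS{(\ite b{x\,x}\false)})}.
\]
When $b\in Z$, a conditional guarded by $b$ lies below both of its branches. Therefore
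\begin{equation}
\label{eq:phi}
\varphi_b(x)\le\cK,\qquad\varphi_b(x)\le\cS,\qquad\varphi_b(x)\le x\cdot x\qquad\qquad(b\in Z,\ x\in D).
\end{equation}
Taking $x=\park\cdot b$ shows that $\park\cdot b$ is a Park element.

\begin{prop}[Common Bound]
\label{prop:bound}
Suppose that there is $q\in Z$ such that $\park\cdot b\le q$ for every $b\in Z$. Then the interpretation given by $D$ is finitary.
\end{prop}
\begin{proof}
Consider the continuous maps
\[
\theta(x):=\test\cdot x=\park\cdot(\ceq\cdot x\cdot x)
\qquad\text{and}\qquad
\theta'(x):=q\cdot\theta(x)\cdot\false .
\]
Since $q\le\true$ and $q\le\false$, we have $\theta'(x)\le\theta(x)$ and $\theta'(x)\le\false$ for all $x$. We shall replace $\theta$ by $\theta'$ below all large numerals.

Let $B:=\{x\mid\ceq\cdot x\cdot x\in Z\}$, which is a closed set. It has two further properties.
\begin{enumerate}
\item[(a)] \emph{The maps $\theta$ and $\theta'$ agree on $B$.} If $x\in B$, then $p:=\theta(x)$ is a Park element, and $q$, $p$ and $\false$ all lie in $\up p$. Hence $\theta'(x)\ge p$ by Lemma~\ref{lem:closure}.
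\item[(b)] \emph{An element outside $B$ lies below $\num n$ for at most one $n$.} If $x\le\num n$ and $x\le\num m$ with $n\ne m$, then $\ceq\cdot x\cdot x$ lies below both $\ceq\cdot\num n\cdot\num n=\true$ and $\ceq\cdot\num n\cdot\num m=\false$.
\end{enumerate}

For $j\in\nat$, let $B_j:=B\cup\bigcup_{n\ge j}\dn\num n$. We claim that this lower set is closed. Let $X\subseteq B_j$ be directed. If $X\subseteq B$, then its supremum is in $B$. Otherwise choose $x\in X\setminus B$, and $n\ge j$ with $x\le\num n$. Every $x'\ge x$ in $X$ is outside $B$, so it lies below some $\num m$. Applying (b) to $x$ gives $m=n$. Hence the supremum of $X$ lies below $\num n$, which proves the claim.

Now define
\[
\theta_j(x):=\begin{cases}\theta'(x)&\text{if }x\in B_j,\\ \theta(x)&\text{otherwise.}\end{cases}
\]
This map is monotone, because $B_j$ is a lower set and $\theta'\le\theta$. It is continuous, because a directed set is contained in $B_j$ if its supremum is in $B_j$, and is eventually outside $B_j$ otherwise. The sets $B_j$ decrease, so the maps $\theta_j$ increase. By (b), the intersection of the sets $B_j$ is $B$. By (a), the supremum of the maps $\theta_j$ is therefore $\theta$.

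Let $\Delta:=\{\abs(\theta_j)\mid j\in\nat\}$. We have $\theta_j(\num n)\le\theta(\num n)=\true$ for all $n$, and $\theta_j(\num n)=\theta'(\num n)\le\false$ for $n\ge j$. This is (F1). Since $\test$ is an abstraction, it denotes $\abs(\theta)=\sup_j\abs(\theta_j)$. Continuity of application then gives (F2).
\end{proof}

\begin{thm}[Cpos with a Meet of the Booleans are Finitary]
\label{thm:meet}
If $\true$ and $\false$ have a greatest lower bound in $D$, then the interpretation given by $D$ is finitary.
\end{thm}
\begin{proof}
If $b\in Z$, then $\park\cdot b$ lies below $\park\cdot\true=\true$ and below $\park\cdot\false=\false$. Hence Proposition~\ref{prop:bound} applies with $q$ the greatest element of $Z$.
\end{proof}

This covers all complete lattices and all bounded complete cpos, whether or not they are continuous.

\subsection{The Case of L-Domains}
\label{sub:L}

We now assume that $D$ is an L-domain. A subset of $Z$ has one supremum in $\dn\true$ and another in $\dn\false$, and these may differ. We show that they agree for compact Park elements. The first lemma says that there are enough of them.

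\begin{lem}[Compact Approximation]
\label{lem:compact}
For every $b\in Z$, the element $\park\cdot b$ is a directed supremum of compact Park elements.
\end{lem}
\begin{proof}
By \eqref{eq:phi}, the map $\varphi_b$ has its values in $\dn\cK$. Write it as a directed supremum of maps $\psi$ as in Lemma~\ref{lem:step}. Then $\park\cdot b$ is the directed supremum of the elements $\fix(\psi)$.

Let $p:=\fix(\psi)$. Then $p=\psi(p)\ll\varphi_b(p)$, so $p$ is a Park element by \eqref{eq:phi}. Moreover $\varphi_b(p)\le p\cdot p\le p$, by \eqref{eq:phi} and Lemma~\ref{lem:closure}. Hence $p\ll p$.
\end{proof}

Write $\im(p):=\{p\cdot x\mid x\in D\}$. The second lemma will allow us to choose a minimal counterexample.

\begin{lem}[Finite Image]
\label{lem:image}
Let $p$ be a compact Park element. Then $\im(p)$ is a finite set of compact Park elements, and it contains $p$. Moreover, $\im(s)\subseteq\im(p)$ for every $s\in\im(p)$.
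\end{lem}
\begin{proof}
We use Lemma~\ref{lem:closure} throughout. First, $p=p\cdot p\in\im(p)$.

The map $\app(p)$ has its values in $\dn p$, so it is a directed supremum of maps $\psi$ as in Lemma~\ref{lem:step}. We have $p\le(\lambda f.\lambda x.f\,x)\cdot p=\abs(\app(p))$. Since $p$ is compact, $p\le\abs(\psi)$ for one of these maps. Then $\app(p)\le\psi\le\app(p)$. It follows that $\im(p)$ is finite and that $p\cdot x\ll p\cdot x$ for all $x$.

Let $s=p\cdot x$. Then $s\le p$, so $s$ lies below $\cK$ and $\cS$. Moreover, $p\le\cS\cdot p\cdot p$ gives $s\le s\cdot s$. Hence $s$ is a Park element.

Finally, $p\le(\lambda f.\lambda x.\lambda y.\,f\,(f\,x\,y))\cdot p$ gives $s\cdot y\le p\cdot(s\cdot y)\le s\cdot y$ for all $y$. Hence $s\cdot y\in\im(p)$.
\end{proof}

The next proof is a diagonal argument in the style of Lawvere~\cite{Law69}. If the two suprema differed, we could build a negation without a fixed point.

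\begin{prop}[Agreement of Suprema]
\label{prop:agree}
If $p_1,\dots,p_k$ are compact Park elements, then
\[
\textstyle\bigvee_\true\{p_1,\dots,p_k\}=\bigvee_\false\{p_1,\dots,p_k\}.
\]
\end{prop}
\begin{proof}
Both sides are defined, since every Park element belongs to $Z$. Suppose that they differ. By Lemma~\ref{lem:image}, the product $\im(p_1)\times\dots\times\im(p_k)$ is finite and contains $(p_1,\dots,p_k)$. In this product, choose a componentwise minimal tuple $(s_1,\dots,s_k)$ such that the elements
\[
\textstyle a:=\bigvee_\true\{s_1,\dots,s_k\}\qquad\text{and}\qquad a':=\bigvee_\false\{s_1,\dots,s_k\}
\]
differ. Each $s_i$ is a compact Park element. Hence the set $O:=\up s_1\cap\dots\cap\up s_k$ is open, is closed under application, and contains all closed pure terms.

For $x\in O$, let $\kappa(x):=\bigvee_x\{s_1,\dots,s_k\}$. By \eqref{eq:relative}, the map $\kappa$ takes equal values on comparable elements of $O$. Note that $\kappa(\true)=a$ and $\kappa(\false)=a'$.

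Now let $x\notin O$. The tuple $(s_1\cdot x,\dots,s_k\cdot x)$ belongs to the same product, by Lemma~\ref{lem:image}. It lies below $(s_1,\dots,s_k)$. It is different from that tuple, since all its components lie below $x$. By minimality, its two suprema agree. We call their common value $\nu(x)$, so that $\nu(x)\in Z$.

Define $h:D\to D$ by
\[
h(x):=\begin{cases}
\false&\text{if }x\in O\text{ and }\kappa(x)=a,\\
\true&\text{if }x\in O\text{ and }\kappa(x)\ne a,\\
\nu(x)&\text{if }x\notin O.
\end{cases}
\]
We check that $h$ is continuous.
\begin{itemize}
\item On the closed set $D\setminus O$, it is a finite join of continuous maps, computed in the lattice $\dn\true$. It is therefore monotone and preserves directed suprema there.
\item On $O$, it takes equal values on comparable elements. These values are $\true$ and $\false$, which lie above all the values taken outside $O$. Hence $h$ is monotone on $D$.
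\item A directed set with supremum $x\in O$ is eventually in $O$, and from then on $h$ is constantly $h(x)$ along it.
\end{itemize}

For every $i$ and every $x$, we have $s_i\cdot x\le h(x)$. This holds by definition if $x\notin O$, and because $s_i\cdot x\le s_i\in Z$ otherwise. By Lemma~\ref{lem:closure},
\[
s_i\le(\lambda f.\lambda x.f\,x)\cdot s_i=\abs(\app(s_i))\le\abs(h).
\]
Thus $\abs(h)\in O$. Applying Curry's fixed-point combinator to $\abs(h)$ yields an element $x\in O$ with $h(x)=x$. If $\kappa(x)=a$, then $x=\false$ and so $\kappa(x)=a'$. If $\kappa(x)\ne a$, then $x=\true$ and so $\kappa(x)=a$. Both cases are contradictory.
\end{proof}

We can now drop the assumption that $D$ is an L-domain and complete the proof of \textbf{(Prop$_{\mathbf 2}$)}.

\begin{thm}[Reflexive Domains are Finitary]
\label{thm:domain}
If the reflexive cpo $D$ is continuous, then the interpretation given by $D$ is finitary.
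\end{thm}
\begin{proof}
The one-point cpo, $D\times D$ and $[D\to D]$ are retracts of $D$, and retracts of domains are domains. Hence the retracts of $D$ form a cartesian closed full subcategory of the category of domains. By Theorem~\ref{thm:jung}, there are two cases.
\begin{itemize}
\item $D$ is an FS-domain. Then Corollary~\ref{cor:cbn} applies.
\item $D$ is an L-domain. Let $q$ be the supremum in $\dn\true$ of all compact Park elements. It is the directed supremum of their finite joins in $\dn\true$, each of which lies below $\false$ by Proposition~\ref{prop:agree}. Hence $q\in Z$. By Lemma~\ref{lem:compact}, we have $\park\cdot b\le q$ for all $b\in Z$. We conclude by Proposition~\ref{prop:bound}.\qedhere
\end{itemize}
\end{proof}

\section{The Equational Theories of the Models}
\label{sec:main}

It remains to combine the syntactic and the semantic results. Let $\mathbb M$ be the class consisting of:
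\begin{enumerate}
\item all reflexive domains, including all filter models that represent every continuous function;
\item all reflexive cpos in which $\true$ and $\false$ have a greatest lower bound;
\item all reflexive objects in the categories of dI-domains, coherence spaces and hypercoherences, and in the relational semantics;
\item all call-by-value models $V$ such that $V_\bot$ is an FS-domain, together with system $\systemV$.
\end{enumerate}
Every member of $\mathbb M$ is finitary, by Theorems~\ref{thm:domain} and~\ref{thm:meet}, Corollary~\ref{cor:cbn}, and Propositions~\ref{prop:cbv} and~\ref{prop:V}.

\begin{cor}[No Model in $\mathbb M$ has an r.e.\ Theory]
\label{cor:main}
Let $\mathcal T$ be the theory of a non-trivial member of $\mathbb M$, or the intersection of a non-empty family of such theories. Then:
\begin{enumerate}
\item $\mathcal T$ is $\Pi^0_2$-hard;
\item $\mathcal T$ is not contained in any consistent $\Sigma^0_2$ theory.
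\end{enumerate}
In particular, $\mathcal T$ is not r.e., and it is none of $\eqv$, $\lambda\beta$, $\lambda\beta\eta$, $\mathcal H$ and $\mathcal H\eta$.
\end{cor}
\begin{proof}
The theory $\mathcal T$ is consistent and contains $\Fin$. Theorem~\ref{thm:hard} thus applies to $\mathcal T$ and to all its consistent extensions. A $\Pi^0_2$-hard set is not $\Sigma^0_2$, whereas the five listed theories are $\Sigma^0_2$.
\end{proof}

The bound cannot be raised, since the theory $\mathcal H^*$ of Scott's model $D_\infty$ is $\Pi^0_2$~\cite{Bar84}. For the question of Honsell and Ronchi Della Rocca, a single equation already suffices.

\begin{cor}[An Unavoidable Equation]
\label{cor:explicit}
The equation $\cU\,\true=\cU\,\false$ holds in every member of $\mathbb M$, but not in $\lambda\beta\eta$.
\end{cor}
\begin{proof}
The equation holds in every member of $\mathbb M$ by Theorem~\ref{thm:least-term}.

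Consider the lazy model $D\cong[D\to D]_\bot$ of~\cite{AO93}. It is a reflexive domain in which $\Omega$ denotes $\bot$ and no abstraction does. Since $\cU\sqsubseteq\Omega$, the term $\cU$ does not $\beta$-reduce to an abstraction. It does not $\beta\eta$-reduce to one either, because $\eta$-steps can be postponed and they send applications to applications.

Hence every $\beta\eta$-reduct of $\cU\,\true$ has the form $t\,\true$, and every $\beta\eta$-reduct of $\cU\,\false$ has the form $t\,\false$. By confluence, the two terms are not $\beta\eta$-convertible.
\end{proof}

\section{Conclusions}

We have shown that a domain model never captures conversion exactly, and that its equality cannot be recursively axiomatised unless it is trivial. The same holds for the stable and relational models, and for the call-by-value models considered here. For the intersection type systems that present these models, neither recursive types nor non-idempotency removes the obstruction.

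The reason is the same in each case. A model that sees a program as the limit of its approximations cannot certify that a loop will keep passing its guard forever. The unreachable exit of the loop therefore influences its meaning. This makes least solutions definable, and least solutions make equality $\Pi^0_2$-hard. The $\omega_1$-continuous model of~\cite{DHP95} shows that some hypothesis of this kind is necessary.

Two questions remain. The first concerns arbitrary reflexive cpos. By Proposition~\ref{prop:bound}, in a non-trivial reflexive cpo with an r.e.\ theory, the Park elements would have no upper bound lying below both Booleans. We do not know whether any reflexive cpo has this property. The second is to describe $\Fin$ syntactically. By Theorem~\ref{thm:hard}, no effective proof system can do so, but an infinitary one might.

\appendix
\section{Technical Proofs}
\label{app}

\subsection{Proof of Lemma~\ref{lem:step}}

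For a finite set $\Sigma$ of pairs $(b,c)$ with $c\ll\varphi(b)$, let
\[
X_\Sigma(x):=\{c\mid(b,c)\in\Sigma,\ b\ll x\}
\qquad\text{and}\qquad
\textstyle\psi_\Sigma(x):=\bigvee_aX_\Sigma(x).
\]
In a domain, each set $\{x\mid b\ll x\}$ is open. Hence $\psi_\Sigma$ is continuous. It has finite image, and it increases with $\Sigma$.

We check that $\psi_\Sigma(x)\ll\varphi(x)$. Let $Y$ be a directed set with supremum $e\ge\varphi(x)$. Every element of the finite set $X:=X_\Sigma(x)$ is $\ll\varphi(x)$, so some $y\in Y$ is an upper bound of $X$. By \eqref{eq:relative},
\[
\textstyle\psi_\Sigma(x)=\bigvee_aX=\bigvee_{\varphi(x)}X=\bigvee_eX=\bigvee_yX\le y .
\]

Finally, $\varphi(x)$ is the supremum of the elements $\varphi(b)$ with $b\ll x$, and each $\varphi(b)$ is the supremum of the elements $c\ll\varphi(b)$. Therefore $\varphi=\sup_\Sigma\psi_\Sigma$.\qed

\subsection{Proof of Lemma~\ref{lem:enum}}

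Call \emph{combination} a term built from variables, $\cI$, $\cK$ and $\cS$ by application. We first show that, if $t$ is a combination, then $\lambda x.t$ is $\eqv$-equal to a combination with the same free variables. We proceed by induction on $t$.
\begin{itemize}
\item If $t=x$, then $\lambda x.t=\cI$.
\item If $t$ is another variable or one of $\cI,\cK,\cS$, then $t$ is a value and $\lambda x.t\eqv\cK\,t$.
\item If $t=t_1\,t_2$, then $\lambda x.t\eqv\cS\,(\lambda x.t_1)\,(\lambda x.t_2)$, because abstractions and variables are values. We conclude by the induction hypothesis.
\end{itemize}
By induction on terms, every closed pure term is then $\eqv$-equal to a closed combination.

Fix a recursive bijection $n\mapsto(\pi_1n,\pi_2n)$ from $\nat$ to $\nat^2$. Define a closed pure value $\cE_0$ by recursion, so that
\[
\cE_0\,\num0\eqv\cI,\qquad\cE_0\,\num1\eqv\cK,\qquad\cE_0\,\num2\eqv\cS,\qquad
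\cE_0\,\num{n+3}\eqv(\cE_0\,\num{\pi_1n})\,(\cE_0\,\num{\pi_2n}).
\]
Every closed combination is $\eqv$-equal to some $\cE_0\,\num m$. It remains to choose a closed pure value $\cE$ with $\cE\,\num n\eqv\cE_0\,\num{\pi_1n}$, since $\pi_1$ takes each value infinitely often.\qed

\end{document}
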